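\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}\newcommand{\T}{\mathbb T}
\newcommand{\X}{\mathbb X}\newcommand{\Hex}{\mathbb H}\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}\newcommand{\Q}{\mathbb Q}\newcommand{\one}{\mathbf 1}
\newcommand{\cC}{\mathcal C}\newcommand{\cD}{\mathcal D}\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}\newcommand{\cG}{\mathcal G}\newcommand{\cM}{\mathcal M}
\newcommand{\eps}{\varepsilon}\newcommand{\lam}{\lambda}
\newcommand{\dist}{\mathrm{dist}}\newcommand{\SA}{\mathrm{SA}}\newcommand{\pr}{\mathrm{pr}}
\newtheorem{theorem}{Theorem}\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}\newtheorem{cor}[theorem]{Corollary}
\newtheorem{question}{Question}
\theoremstyle{definition}\newtheorem{defn}[theorem]{Definition}

\begin{document}
\title{A first-order phase transition for hard spheres in a flat space}
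\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that identical hard spheres can undergo a first-order phase transition in a flat space. For every $d\ge2$ and all large $k$, consider the hard sphere model in $\R^{d+k}$ with periodic boundary conditions in $k$ directions. For an open set of period lattices, all of whose nonzero vectors are longer than the sphere diameter, there is an activity $\lam_c$ such that:
\begin{enumerate}
\item The pressure is not differentiable at $\lam_c$, and the density jumps by a factor bounded away from one.
\item There are two translation invariant Gibbs measures at $\lam_c$.
\item $\lam_c$ is within an absolute constant factor of the general uniqueness bound $e/C_\phi$.
\end{enumerate}
The problem with no periodic directions remains open.
\end{abstract}
\maketitle

\section{Introduction}

The hard sphere model describes a gas of impenetrable particles: it is a Poisson process conditioned on its points being the centers of a sphere packing. Since the simulations of Alder and Wainwright~\cite{AW} it has been expected to have a first-order phase transition, that is, an activity at which the density jumps. No phase transition has been proved in $\R^n$ for any $n$.

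Most rigorous work concerns the absence of a transition. Michelen and Perkins proved uniqueness of the Gibbs measure for repulsive potentials at activities $\lam<e/C_\phi$ in general metric measure spaces~\cite{MP1,MP2}. In~\cite{MP3} they proved strong spatial mixing in $\R^n$ and derived identities and algorithms for the pressure. G\"obel, Jenssen, Michelen, Pappik, Perkins and Schiller~\cite{GJ} improved the bound for hard spheres in $\R^n$ by a factor exponential in $n$. In the other direction, Bowen, Michelen and Perkins~\cite{BMP} proved non-uniqueness for hard spheres in the hyperbolic plane. Their argument depends on non-amenability and does not apply in flat geometry.

Here we prove a first-order transition for Euclidean hard spheres with periodic boundary conditions in some of the directions. We start with the model.

Let $d\geq 2$, let $\Gamma\subset\R^k$ be a lattice of full rank, and put $\T=\R^k/\Gamma$ and $\X=\R^d\times\T$. We give $\X$ its flat metric and the product of Lebesgue measure with the Haar probability measure. Two points \emph{conflict} if their distance is less than $1$, and $\chi(X)$ is the indicator that the configuration $X$ has no conflicts. If $\Gamma$ has no nonzero vector of length at most $1$, then conflict-free configurations are exactly the $\Gamma$-periodic packings of $\R^{d+k}$ by balls of diameter $1$.

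For bounded $\Lambda\subset\R^d$, the \emph{partition function} and the \emph{pressure} at activity $\lam$ are
\[
Z_\Lambda(\lam)=\sum_{N\ge0}\frac{\lam^N}{N!}\int_{(\Lambda\times\T)^N}\chi(z_1,\dots,z_N)\,dz\,,\qquad p(\lam)=\lim_{L\to\infty}\frac{\log Z_{[0,L)^d}(\lam)}{L^d}\,.
\]
The limit exists and is convex in $\log\lam$. The one-sided derivatives $\rho_\pm(\lam)=\lam p'(\lam\pm)$ are densities of translation invariant Gibbs measures at activity $\lam$, obtained as limits from the right and from the left (see~\cite{Ru1,FV} for background). We write $C_\phi$ for the measure of a ball of radius $1$ in $\X$.

\begin{theorem}\label{thm:main}
There are absolute constants $c_*,C_*>0$ with the following property. For every $d\ge2$ and every sufficiently large $k$ there is a nonempty open set of lattices $\Gamma\subset\R^k$, none having a nonzero vector of length at most $1$, for which the hard sphere model on $\R^d\times\R^k/\Gamma$ has an activity $\lam_c\le C_*/C_\phi$ with
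\[
\rho_+(\lam_c)\ge(1+c_*)\,\rho_-(\lam_c)>0\,.
\]
In particular, the pressure is not differentiable at $\lam_c$, and there are two translation invariant Gibbs measures at $\lam_c$ with different densities.
\end{theorem}

To our knowledge this is the first proof of a phase transition for identical hard spheres in a flat space. It also shows that the bound $e/C_\phi$ has the right order for hard spheres on flat manifolds, although by~\cite{GJ} it is exponentially far from the truth in $\R^n$.

Theorem~\ref{thm:main} does not settle the problem in $\R^n$. The dimension $k$ is large, the lattices are specially chosen, and the shortest periods are close to the sphere diameter. The proof uses the fact that the exclusion ball, of radius $1$, wraps around the torus even though the spheres themselves do not.

Earlier proofs of phase transitions in the Euclidean continuum treat other interactions. They include two species~\cite{Ru2}, many-body forces~\cite{LMP,DR}, and hard particles with special shapes or finitely many orientations~\cite{BLRW,DGJ}. More recent work treats pair potentials adapted to a grid~\cite{HJLP} and specially constructed radial potentials with tails~\cite{OA}.

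\subsection{A criterion for a first-order transition}

We deduce Theorem~\ref{thm:main} from a statement that does not mention balls. Let $\Hex$ be the quotient of $\R^2$ by the hexagonal lattice of spacing $1$, let $|a|$ be the distance from $a\in\Hex$ to $0$, and set
\[
K(x,a)=e^{-|x|^2-|a|^2},\qquad (x,a)\in\R^d\times\Hex\,.
\]
Any bounded measurable set $\cC=-\cC\subset\X$ defines a hard-core model in which $z$ and $z'$ conflict when $z-z'\in\cC$. Below, $C_0$ is an absolute constant fixed in Section~\ref{sec:tori}.

\begin{defn}\label{def:thin}
The set $\cC$ is \emph{$(\eps,\sigma)$-thin} if there is a continuous surjective homomorphism $\pr:\T\to\Hex$ such that $K_\eps=\eps^{-1}\one_\cC$ satisfies:
\begin{itemize}
\item[(T1)] For each $x$, the average of $K_\eps(x,\cdot)$ over each fiber of $\pr$ is at most $C_0e^{-|x|}$.
\item[(T2)] Convolution with $K_\eps-K$ has norm at most $\sigma$ on $L^2(\X)$.
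\end{itemize}
\end{defn}

Here and below, functions on $\R^d\times\Hex$ are lifted to $\X$ through $\pr$.

\begin{theorem}\label{thm:crit}
Let $d\ge2$. There are constants $\zeta>0$ and $0<\rho_0<\rho_1$ such that for every $\gamma>0$ the following holds when $\eps$ and $\sigma$ are small enough. If $\cC$ is $(\eps,\sigma)$-thin, then there is $\lam_c$ with
\[
|\eps\lam_c-\zeta|\le\gamma\,,\qquad|\eps\rho_-(\lam_c)-\rho_0|\le\gamma\,,\qquad\eps\rho_+(\lam_c)\ge\rho_1-\gamma\,.
\]
The numbers $\zeta\int K$ and $\rho_1/\rho_0$ do not depend on $d$.
\end{theorem}

\begin{prop}\label{prop:tori}
Let $d\ge2$ and $\sigma>0$. There is $\eps\le\sigma$ such that for every sufficiently large $k$ there are $D>0$ and a nonempty open set of lattices $\Gamma\subset\R^k$ with two properties: $\Gamma$ has no nonzero vector of length at most $D$, and the ball of radius $D$ about $0$ in $\R^d\times\R^k/\Gamma$ is $(\eps,\sigma)$-thin.
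\end{prop}

By (T2), the measure of this ball is $\eps(\int K+O(\sigma))$. Theorem~\ref{thm:main} therefore follows on dividing all lengths by $D$.

\subsection{Methods}

On a torus with many short periods, conflicts can be made rare and pseudorandom. Their average effect is the kernel $K$, which is not positive definite because $|a|^2$ has a cusp. We then lengthen the periods without changing this effect. For this we use Siegel's mean value theorem~\cite{Si} and a stretching argument in the spirit of Rogers~\cite{Ro}.

Next we show that a thin hard-core model is described locally by a mean-field functional. As in~\cite{MP3}, a boundary condition is encoded by the activity function it induces. We reveal particles one at a time, as in the method of Kleitman and Winston~\cite{KW}. Writing the functional as the integral of a nonnegative density follows Lebowitz, Mazel and Presutti~\cite{LMP}. The cubic-term argument for a discontinuous mean-field transition is classical; see~\cite{CP}.

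The main difficulty is to pass from this approximation to an exact singularity. The dense mean-field phase has a continuous degeneracy, and we have no cluster expansion for it. We use contours as in Pirogov--Sinai theory~\cite{Za,FV}, but replace the expansion by one inequality: a region in a single phase cannot exceed the bulk pressure by more than a small multiple of its surface area. To prove it we cover space with overlapping random copies of the region, following Matheron's dead leaves model~\cite{Ma}, and glue the visible parts. Submodularity of entropy, used as in Shearer's inequality~\cite{CGFS}, shows that the visible parts carry their share of the free energy.

\subsection{Open questions}

\begin{question}
Does the hard sphere model have a phase transition in $\R^n$ for some $n$?
\end{question}

Our gluing step needs states of the same phase to be joined at negligible cost per unit area. This should fail for crystals with different orientations.

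\begin{question}
What is the smallest $k$ for which a phase transition can be proved on some $\R^d\times\R^k/\Gamma$?
\end{question}

\subsection{Outline}

Section~\ref{sec:mf} analyzes the mean-field functional, and Section~\ref{sec:tori} proves Proposition~\ref{prop:tori}. Section~\ref{sec:est} compares partition functions with the functional. Sections~\ref{sec:cut} and~\ref{sec:glue} contain the cutting and gluing estimates, and Section~\ref{sec:proof} proves Theorem~\ref{thm:crit}. Unless we say otherwise, the positive constants $C$ and $c$ depend only on $d$.

\section{Preliminaries}\label{sec:mf}

Put $G(x)=(2/\pi)^{d/2}e^{-2|x|^2}$ and $U(a)=\pi^{d/2}e^{-|a|^2}$, so that $K(x,a)=(G*G)(x)\,U(a)$. For $\zeta>0$ let $\varphi(t)=t\log(t/\zeta)-t$. For $g\ge0$ on $\Hex$ define
\[
\cF(g)=\int_\Hex\varphi(g)+\frac12\langle g,U*g\rangle\,.
\]
Let $p_*=-\min\cF$ and let $\cM$ be the set of minimizers.

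\begin{lemma}\label{lem:mf}
There is $\zeta>0$ for which the following hold.
\begin{enumerate}
\item Every $g\in\cM$ satisfies $g=\zeta e^{-U*g}$. The minimizers are uniformly Lipschitz and satisfy $c\le g\le\zeta$.
\item $\cM$ has finitely many connected components $\cM_0,\cM_1,\dots$, and at least two. Any two points of a component are joined inside it by a path of length at most $C$ in the supremum norm.
\item $\cM_0$ consists of one constant function $\rho_0$, and $\rho_1:=\min\{\int g:g\in\cM\setminus\cM_0\}>\rho_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
For any $\zeta$, minimizers exist by the direct method. They are positive because $\varphi'(0)=-\infty$, so they satisfy the Euler--Lagrange equation. This gives (1) and the compactness of $\cM$.

The function $U$ is smooth near $0$. If all its Fourier coefficients were nonnegative, Fatou's lemma applied to second differences at $0$ would give $\sum|\xi|^2\hat U(\xi)<\infty$. Then $U$ would be $C^2$, whereas it has a cusp along the edges of the Voronoi cell. So $\min\hat U=-\mu<0$. By symmetry, the minimum is attained at three frequencies related by rotations through $2\pi/3$, and these satisfy $\xi_1+\xi_2+\xi_3=0$.

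The only constant critical point $\rho$ is given by $\rho e^{\rho\int U}=\zeta$. For $\psi\ge-1$,
\[
\frac{\cF(\rho(1+\psi))-\cF(\rho)}{\rho}=\int\big((1+\psi)\log(1+\psi)-\psi\big)+\frac\rho2\langle\psi,U*\psi\rangle\,.
\]
The right-hand side is affine in $\rho$, so it is nonnegative for all $\psi$ exactly when $\rho$ lies in a closed interval $[0,\rho_0]$. For small $\zeta$ the functional is strictly convex on $\{0\le g\le\zeta\}$, so $\rho_0>0$. If $\rho=1/\mu$ and $\psi=t\sum_j\cos(2\pi\xi_j\cdot a)$, the right-hand side is $-t^3/4+O(t^4)$. Hence $\rho_0<1/\mu$.

Let $\zeta$ correspond to $\rho_0$. The operator $\psi\mapsto\psi+\rho_0U*\psi$ is invertible. By the implicit function theorem, for parameters near $\zeta$ the only critical point near $\rho_0$ is constant. Thus $\rho_0$ is isolated in $\cM$. Moreover, minimizers for parameters decreasing to $\zeta$ are nonconstant, so they have a nonconstant limit point in $\cM$.

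Let $g\in\cM$ be nonconstant and put $\rho=\int g$. Since $\cF(g)\le\cF(\rho)$, the strict Jensen inequality gives $\langle g,U*g\rangle<\rho^2\int U$. By (1),
\[
\rho_0+\tfrac12\rho_0^2\textstyle\int U=p_*=\rho+\frac12\langle g,U*g\rangle<\rho+\frac12\rho^2\int U\,.
\]
So $\rho>\rho_0$, and (3) follows by compactness.

Finally, $g\mapsto g-\zeta e^{-U*g}$ is real analytic on $C(\Hex)$, and its derivative is the identity plus a compact operator. By Lyapunov--Schmidt reduction, $\cM$ is locally the zero set of the analytic function $\cF+p_*$ on a finite-dimensional analytic manifold. A compact semianalytic set has finitely many components, and any two points of one component are joined inside it by an arc of bounded length~\cite[Corollary 2.7 and Theorem 6.10]{BM}. Covering $\cM$ by finitely many such sets proves (2).
\end{proof}

We fix this $\zeta$ and put $M=8\zeta$. The dimension enters $\cF$ only through the factor $\pi^{d/2}$, which can be scaled out. So $\zeta\int K$ and $\rho_1/\rho_0$ do not depend on $d$.

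Let $0\le f\le M$ be a function on $\R^d\times\Hex$. We write $Kf$ for the convolution $K*f$, write $f(x)$ for $f(x,\cdot)$, and put $\bar f=G*f$. For $f$ and $f'$ with disjoint bounded supports define
\[
I(f)=\int\varphi(f)+\frac12\langle f,Kf\rangle\,,\qquad I(f\mid f')=I(f)+\langle f,Kf'\rangle\,.
\]
The \emph{excess} of $f$ at $x$ is
\[
\cE_f(x)=\int G(x-y)\int_\Hex\varphi(f(y))\,dy+\frac12\langle\bar f(x),U*\bar f(x)\rangle+p_*\,.
\]
If $f$ has bounded support then
\begin{equation}\label{eq:IE}
I(f)=\int_{\R^d}(\cE_f-p_*)\,.
\end{equation}

\begin{lemma}\label{lem:excess}
Let $0\le f,f'\le M$.
\begin{enumerate}
\item $0\le\cE_f\le C$. If $f=f'$ within distance $s$ of $x$, then $|\cE_f(x)-\cE_{f'}(x)|\le Ce^{-s}$.
\item For every $g\in\cM$ we have $\cE_f(x)\le C\int G(x-y)\|f(y)-g\|_2^2\,dy$.
\item For all $R,\gamma>0$ there is $\gamma'>0$ such that $\cE_f(x)\le\gamma'$ implies $\int_{|y-x|\le R}\|f(y)-g\|_1\,dy\le\gamma$ for some $g\in\cM$.
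\end{enumerate}
\end{lemma}

\begin{proof}
Since $\varphi''\ge1/M$ on $(0,M]$,
\begin{equation}\label{eq:jensen}
\cE_f(x)\ge\big(\cF(\bar f(x))+p_*\big)+\frac1{2M}\int G(x-y)\|f(y)-\bar f(x)\|_2^2\,dy\,.
\end{equation}
This gives $\cE_f\ge0$, and the rest of (1) is immediate. For (2), expand around $g$. The linear terms cancel by the Euler--Lagrange equation, and the remainder is at most quadratic because $g\ge c$.

A bounded minimizing sequence for $\cF$ has a subsequence converging weakly to a point of $\cM$. The quadratic term converges along it, so $\int\varphi$ converges too, and uniform convexity makes the convergence strong. Now (3) follows from~\eqref{eq:jensen}, since $G$ is bounded below on bounded sets.
\end{proof}

\section{Flat tori with thin balls}\label{sec:tori}

\begin{proof}[Proof of Proposition~\ref{prop:tori}]
We choose four parameters in the order $s,n,\theta,k'$, each large in terms of the previous ones.

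\emph{Step 1: short periods.} Let $\Phi$ be the standard normal distribution function and put $\eps=\Phi(-s)$. Let $b$ be uniform on $(\R/\alpha\Z)^n$, where $\alpha^2=s\sqrt{180/n}$. Then $|b|^2$ is a sum of $n$ independent terms and has variance $s^2$. Put $R^2=\E|b|^2-s^2$. Write $\Hex\times(\R/\alpha\Z)^n=\R^{n+2}/\Gamma_0$, and let
\[
\cC_0=\{(x,a,b):|x|^2+|a|^2+|b|^2<R^2\}\,.
\]

As $n\to\infty$, the probability $\Prob(|b|^2<R^2-t)$ converges uniformly in $t$ to $\Phi(-s-t/s)$. The ratio $\Phi(-s-t/s)/\eps$ is at most $Ce^{-t}$ for $t\ge-1$, and it tends to $e^{-t}$ as $s\to\infty$. Using Hoeffding's inequality for $t$ large in terms of $s$, we obtain for all large $n$
\begin{equation}\label{eq:tail}
\Prob(|b|^2<R^2-t)\le C\eps e^{-t}\qquad(t\ge-1)\,,
\end{equation}
with an absolute constant $C$.

We claim that the Fourier transform of $\eps^{-1}\one_{\cC_0}-K$ is bounded by $\sigma/3$. For characters that do not depend on $b$, this follows from the two limits above and dominated convergence. Suppose a character depends on $b_j$. Replacing $b_j$ by $0$ changes $|b|^2$ by less than $\alpha^2$. So the transform of $\one_{\cC_0}$ at this character is at most
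\[
\iint\Prob\big(\big||b|^2+|x|^2+|a|^2-R^2\big|\le\alpha^2\big)\,dx\,da\,,
\]
which tends to $0$ as $n\to\infty$. The transform of $K$ vanishes there, so the claim holds.

\emph{Step 2: adding a dense lattice.} Put $D^2=k'/(2\theta)$. Let $\Gamma_1\subset\R^{k'}$ be a Haar-random lattice whose covolume is $e^{-\theta R^2}$ times the volume of a ball of radius $D$. Siegel's theorem~\cite{Si} states that the expected number of nonzero points of $\Gamma_1$ in a set equals the volume of the set divided by the covolume. Let $\iota:\Gamma_0\to\R^{k'}/\Gamma_1$ be a uniformly random homomorphism, and define
\[
\Gamma=\{(\gamma,v):\gamma\in\Gamma_0,\ v\in\iota(\gamma)+\Gamma_1\}\subset\R^k,\qquad k=n+2+k'\,.
\]
The torus $\T=\R^k/\Gamma$ maps onto $\R^{n+2}/\Gamma_0$ with fibers $\R^{k'}/\Gamma_1$, and hence onto $\Hex$. Let $\cC_1$ be the ball of radius $D$ in $\R^d\times\T$, and lift $\cC_0$ to the same space.

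For $(x,y)\in\R^d\times\R^{n+2}$ put $\varrho^2=|x|^2+\dist(y,\Gamma_0)^2$. By a union bound, the fraction of the fiber above $(x,y)$ lying in $\cC_1$ is at most
\begin{equation}\label{eq:cover}
\sum_{\gamma\in\Gamma_0}e^{\theta R^2}\Big(1-\frac{|x|^2+|y-\gamma|^2}{D^2}\Big)_+^{k'/2}\le C_{n,s}\,e^{\theta(R^2-\varrho^2)}\,.
\end{equation}
For large $\theta$ this is at most $\eps e^{-|x|^2}$ whenever $\varrho^2\ge R^2+1$. Together with~\eqref{eq:tail}, this proves (T1) for $\cC_1$ and all its subsets, with an absolute constant $C_0$.

Now suppose $\varrho<R$. The term of~\eqref{eq:cover} for the nearest $\gamma$, call it $\mu$, tends to $e^{\theta(R^2-\varrho^2)}$ as $k'\to\infty$. It is the mean number of points of a uniform translate of $\Gamma_1$ in a certain ball $B$. Applying Siegel's theorem to $v\mapsto|B\cap(B+v)|$ shows that this number has variance $\mu$. So the expected uncovered fraction of the fiber is at most $1/\mu$. By dominated convergence, $\E\|\one_{\cC_1}-\one_{\cC_0}\|_1\le\eps\sigma/12$ when $\theta$ and then $k'$ are large.

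\emph{Step 3: removing short vectors.} For $\gamma\ne0$ the point $\iota(\gamma)$ is uniform. Hence for $t\le1$ the expected number of nonzero vectors of $\Gamma$ of length at most $tD$ is at most $t^{k'}N$, where $N=\sum_\gamma e^{\theta(R^2-|\gamma|^2)}$ does not depend on $k'$. Put $A=\log(4N)$. By Markov's inequality there is an outcome for which:
\begin{itemize}
\item $\|\one_{\cC_1}-\one_{\cC_0}\|_1\le\eps\sigma/3$;
\item the set $V$ of nonzero vectors of length at most $D$ has at most $4N$ elements;
\item every vector in $V$ is longer than $(1-A/k')D$.
\end{itemize}
Define a new Euclidean norm on $\R^k$ by
\[
\|z\|_*^2=|z|^2+\frac{4A}{k'}\sum_{v\in V}\frac{\langle z,v\rangle^2}{|v|^2}\,.
\]
For large $k'$, every nonzero $v\in\Gamma$ has $\|v\|_*>D$.

Give $\R^k$ any Euclidean norm between $\|\cdot\|_*$ and $(1+k^{-2})\|\cdot\|_*$, and let $\cC\subset\cC_1$ be the resulting ball of radius $D$ in $\R^d\times\T$. The ball in $\R^{d+k}$ loses a fraction $O(1/k')$ of its volume, where the implied constant depends on $N$. Its original volume divided by the volume of $\T$ is bounded as $k'\to\infty$, by~\eqref{eq:cover}. Therefore $\|\one_{\cC_1}-\one_\cC\|_1\le\eps\sigma/3$ for large $k'$. Adding the three errors proves (T2).

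The allowed norms form a set with nonempty interior. After a linear change of coordinates they correspond to a nonempty open set of lattices in standard Euclidean space.
\end{proof}

\section{Estimates for partition functions}\label{sec:est}

For the rest of the paper $\cC$ is $(\eps,\sigma)$-thin. We first fix a large integer $m$ and put
\[
\tau=1/m\,,\qquad r=2\log m\,,\qquad\ell=m^3\,.
\]
Next we fix a multiple $w$ of $2\ell$ that is large in terms of $m$, and put
\[
\delta=\tau/w\,,\qquad\eta=\delta^2\,,\qquad h_0=\eta/(2M)\,.
\]
The activity is $\lam=\zeta e^h/\eps$ with $|h|\le h_0$. Finally we take $\eps$ and $\sigma$ small. A term $o(1)$ tends to $0$ as $\eps,\sigma\to0$ with $m$ and $w$ fixed, uniformly in everything else. The constants $C$ and $c$ do not depend on $m$ or $w$.

The cubes of the grids of side $1$, $\ell$ and $w$ in $\R^d$ are called \emph{cells}, \emph{tiles} and \emph{blocks}. We identify $B\subset\R^d$ with $B\times\T$, and write $\SA(B)$ for its surface area and $X_B$ for the part of $X$ in $B$. Let $\varpi_B=\sum_N\frac{\lam^N}{N!}dz_1\cdots dz_N$ be the reference measure on configurations in $B$; it factorizes over disjoint sets. Let $\chi(X\mid Y)$ indicate that $X$ has no conflicts within itself or with $Y$. Let $a_Y(z)$ indicate that $z$ conflicts with no point of $Y$, so that $\lam a_Y$ is the activity function induced by $Y$.

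Partition $[0,1)^d\times\Hex$ into at most $\eps^{-1/2}$ \emph{bins} of equal measure and diameter $o(1)$. Extend the partition periodically and lift it to $\X$. Let $\Pi$ denote averaging over bins. By (T1), convolution with $K_\eps$ is bounded on $L^1$ and $L^\infty$. By (T2) and the Lipschitz continuity of $K$,
\begin{equation}\label{eq:op}
\|K_\eps(1-\Pi)\|_{L^2\to L^2}=o(1)\,.
\end{equation}

A bin $b$ is \emph{overfull} if it contains more than $M|b|/\eps$ particles. Let $X^\flat$ be $X$ with all overfull bins emptied. The \emph{profile} $f_X$ equals $\eps|X^\flat\cap b|/|b|$ on each bin $b$, so $0\le f_X\le M$. A tile supports $e^{o(1/\eps)}$ profiles. For a profile $f$ on a tile, let $\Q_f$ be the law of the configuration with $\eps^{-1}\int_bf$ independent uniform particles in each bin $b$. By Stirling's formula, the restriction of $\varpi$ to these bin counts is
\begin{equation}\label{eq:stirling}
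\exp\Big(\eps^{-1}\Big[-\int\varphi(f)+h\int f+o(1)\Big]\Big)\,\Q_f\,.
\end{equation}
Since $M\ge2e\eps\lam$, the overfull configurations of a bin have total $\varpi$-measure at most $1$.

For a cell $q$ and a union of cells $D$, define the \emph{discrepancies}
\[
d_q(Y)=\|\Pi a_Y-e^{-Kf_Y}\|_{L^1(q)}\,,\qquad\Delta(Y,D)=\sum_{q\subset D}\sqrt{d_q(Y)}\,.
\]
If $Y$ is obtained from $Y'$ by emptying some bins, then (T1) gives
\begin{equation}\label{eq:dlip}
|d_q(Y')-d_q(Y)|\le C\eps\sum_{z\in Y'\setminus Y}e^{-\dist(z,q)}\,.
\end{equation}

\subsection{Free volume}

The next lemma shows that conditioning on an event of exponentially small probability cannot change the free volume.

\begin{lemma}\label{lem:free}
Fix $L>0$. Let $f$ be a profile on a tile and let $\mathcal A$ be an event with $\Q_f(\mathcal A)\ge e^{-L/\eps}$. Then for every cell $q$,
\[
\big\|\,\Q_f[a_X\mid\mathcal A]-e^{-Kf}\big\|_{L^1(q)}=o(1)\,.
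\]
\end{lemma}

\begin{proof}
Let $N=\eps^{-1}\int f$, which we may assume is positive, and put $\bar p=f/(\eps N)$. Let $J\le\ell^d\eps^{-1/2}$ be the number of bins in the tile. Sample $X$ from $\Q_f(\cdot\mid\mathcal A)$ and list its points in a uniformly random order $z_1,\dots,z_N$. Their law is that of independent samples from $\bar p$, conditioned on an event of probability at least $(N+1)^{-J}e^{-L/\eps}$.

Let $p_j$ be the conditional density of $z_{j+1}$ given $z_1,\dots,z_j$. The chain rule for relative entropy gives
\[
\sum_j\E\int p_j\log(p_j/\bar p)\le(L+1)/\eps\,.
\]
By exchangeability, $\Pi p_j$ is the bin distribution of the last $N-j$ points. These form a uniform subsample, so $\E\|\Pi p_j-\bar p\|_1\le\sqrt{J/(N-j)}$.

For $t>1$ put $p_j'=p_j\one_{p_j\le t\bar p}$. Then
\[
\|p_j-p_j'\|_1\le\frac{1+\int p_j\log(p_j/\bar p)}{\log t}\,,\qquad\|p'_j\|_2\le t\|\bar p\|_2\,.
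\]
Write $p_j-\bar p=(\Pi p_j-\bar p)+(1-\Pi)(p_j-p_j')+(1-\Pi)p_j'$, and apply~\eqref{eq:op} to the last term. This gives
\[
\eps\sum_j\E\|K_\eps(p_j-\bar p)\|_{L^1(q)}\le C\eps\sqrt{JN}+\frac{C(L+1+\eps N)}{\log t}+o(1)\,t\|f\|_2\,.
\]
Since $t$ is arbitrary, the left-hand side is $o(1)$.

Let $v_j=\E\,a_{\{z_1,\dots,z_j\}}$. Then $v_{j+1}=\E[a_{\{z_1,\dots,z_j\}}(1-\eps K_\eps p_j)]$, and so
\[
|v_{j+1}-v_j(1-\eps K_\eps\bar p)|\le\eps\,\E|K_\eps(p_j-\bar p)|\,.
\]
Hence $v_N$ is within $o(1)$ of $(1-K_\eps f/N)^N$ in $L^1(q)$. This function is within $\int(K_\eps f)^2/N\le C\eps$ of $e^{-K_\eps f}$, and (T2) finishes the proof.
\end{proof}

\begin{cor}\label{cor:typ}
There are $\omega=o(1)$ and $L_\eps\to\infty$ such that the following holds for every measurable $a:\X\to[0,1]$ and every profile $f$ on a tile. With $\Q_f$-probability at least $1-e^{-L_\eps/\eps}$,
\begin{equation}\label{eq:typ}
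\|\Pi(aa_X)-(\Pi a)e^{-Kf}\|_{L^1(q)}\le\omega\quad\text{for every cell }q\,.
\end{equation}
\end{cor}

\begin{proof}
By a diagonal argument it suffices to treat fixed $\omega$ and $L$. Cells far from the tile satisfy~\eqref{eq:typ} automatically, so we may fix $q$. The function $e^{-Kf}$ is uniformly Lipschitz. So failure implies $\int_q\psi a(a_X-e^{-Kf})\ge\omega/2$ for one of $e^{o(1/\eps)}$ sign functions $\psi$ that are constant on bins. By Lemma~\ref{lem:free}, each of these events eventually has probability less than $e^{-(L+1)/\eps}$.
\end{proof}

We call $X$ \emph{$a$-typical} if~\eqref{eq:typ} holds. A tile $T$ is \emph{rough} for a configuration $X$ if $X^\flat_T$ is not $1$-typical. Thus a tile that is not rough has $d_q(X_T^\flat)\le\omega$ for all $q$.

\subsection{Upper and lower bounds}

\begin{lemma}\label{lem:tile}
Let $T$ be a tile, let $Y$ be a finite configuration outside $T$, and put $W(f)=\Q_f(\chi(X\mid Y)=1)$. For every profile $f$ on $T$ there is a profile $f'\le f$ with
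\[
\|f-f'\|_1+\Big|\eps\log W(f')+\langle f',Kf_Y\rangle+\tfrac12\langle f',Kf'\rangle\Big|\le C\Delta(Y,T)+o(1)\,.
\]
\end{lemma}

\begin{proof}
We build $f'$ one particle at a time, starting from $0$. Put $u=\Pi e^{-K(f_Y+f')}$. It is bounded below by a constant $c_0$ depending only on $d$. Adding a particle to a bin multiplies $W(f')$ by the value on that bin of
\[
v=\Pi\big(a_Y\,\Q_{f'}[a_X\mid\chi(X\mid Y)=1]\big)\,.
\]
Let $L=M\ell^d\log(2/c_0)$. As long as $W(f')\ge e^{-L/\eps}$, Lemma~\ref{lem:free} gives $\|v-u\|_{L^1(q)}\le s_q^2$ for each cell $q\subset T$, where $s_q=\sqrt{d_q(Y)}+o(1)$.

Add a particle whenever there is a bin with $f'<f$ and $|v-u|\le s_q$ inside a cell with $s_q\le c_0/2$. Each step multiplies $W$ by at least $c_0/2$, so the condition $W(f')\ge e^{-L/\eps}$ persists. When we stop, Markov's inequality shows that the unfilled bins of each cell $q$ have measure at most $Cs_q$.

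A step in $q$ changes $\eps\log W$ by $\eps(\log u+O(s_q))$. It changes $\langle f',Kf_Y\rangle+\frac12\langle f',Kf'\rangle$ by $\eps(-\log u+o(1))$. There are at most $M/\eps$ steps in each cell, and the lemma follows.
\end{proof}

\begin{prop}\label{prop:UL}
Let $D$ be a finite union of tiles and let $Y$ be a finite configuration outside $D$.
\begin{enumerate}
\item If $\mathrm{ro}(X)$ is the number of rough tiles of $X$, then
\[
\eps\log\int e^{[I(f_X\mid f_Y)+w^d\,\mathrm{ro}(X)]/\eps}\chi(X\mid Y)\,\varpi_D(dX)\le(M|h|+o(1))|D|+C\Delta(Y^\flat,D)\,.
\]
\item If $f$ is supported on $D$ and equals an element of $\cM$ on each cell of $D$, then
\[
\eps\log\int\chi(X\mid Y)\,\varpi_D(dX)\ge-I(f\mid f_Y)+h\int f-o(1)|D|-C\Delta(Y,D)\,.
\]
\end{enumerate}
\end{prop}

\begin{proof}
We induct on the number of tiles. Let $T\subset D$ be a tile and put $D'=D\setminus T$. For $X$ in $T$ with no overfull bins, \eqref{eq:dlip} gives
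\[
\Delta(Y\cup X,D')\le\Delta(Y,D')+C\ell^d\,.
\]
If $X$ is $a_Y$-typical then also $d_q(Y\cup X)\le d_q(Y)+\omega$ for every $q$. Combining this with~\eqref{eq:dlip} for distant cells improves the term $C\ell^d$ to $o(1)$.

For (1), bound $\chi(X\mid Y)$ by $\chi(X^\flat\mid Y^\flat)$ and integrate out the overfull bins. This costs a factor $2$ per bin, so we may assume that no bin is overfull. Apply the induction hypothesis to $D'$ with boundary condition $Y\cup X_T$, and then integrate over $X_T$ for each profile $f$ on $T$. If $X_T$ is $a_Y$-typical and not rough, use~\eqref{eq:stirling} and the inequality $W(f)\le W(f')$, with $f'$ from Lemma~\ref{lem:tile}. The remaining $X_T$ have $\Q_f$-probability at most $2e^{-L_\eps/\eps}$. This outweighs their other factors, which are at most $e^{Cw^d/\eps}$.

For (2), round $f$ on $T$ to a profile, with error $o(1)$, and take $f'$ from Lemma~\ref{lem:tile}. Since $f\ge c$ on $T$, replacing $f$ by $f'$ there changes $I(f\mid f_Y)-h\int f$ by at most $C\Delta(Y,T)+o(1)$. By Corollary~\ref{cor:typ}, at least half of $W(f')$ comes from $a_Y$-typical configurations. Restrict to these and apply the induction hypothesis to $D'$.
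\end{proof}

Put $P(h)=\eps\,p(\zeta e^h/\eps)-p_*$. Taking $Y=\emptyset$ and $D$ a large box in Proposition~\ref{prop:UL}, and using~\eqref{eq:IE}, we obtain
\begin{equation}\label{eq:apriori}
P(0)\le o(1)\,,\qquad P(h)\ge h\int g-o(1)\ge-\eta\quad\text{for all }g\in\cM\,.
\end{equation}

\section{Cutting}\label{sec:cut}

\subsection{Boundary terms}

For a union of tiles $B$, let $B^\circ$ be the set of points at distance at least $r$ from its complement. Define
\[
\Psi_B(f)=I(f\one_B)-\int_{B^\circ}\cE_{f\one_B}=\int_{\R^d}\big(\one_{x\notin B^\circ}\,\cE_{f\one_B}(x)-p_*\big)\,dx\,.
\]
This is $-p_*|B|$ plus a boundary term. We will weight configurations in $B$ by $e^{\Psi_B(f_X)/\eps}$, which compensates for the interactions lost when $B$ is cut out of a larger region.

\begin{lemma}\label{lem:mod}
Let $\cD(B,B')=Cm^2\sum_{q\subset B}\sum_{q'\subset B'}e^{-\dist(q,q')/4}$, with $C$ a large enough constant. Then
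\[
|\Psi_{B_1}+\Psi_{B_2}-\Psi_{B_1\cup B_2}-\Psi_{B_1\cap B_2}|\le\cD(B_1\setminus B_2,\,B_2\setminus B_1)\,.
\]
\end{lemma}

\begin{proof}
If two sets agree within distance $s$ of $x$, their integrands at $x$ differ by at most $Ce^{r-s}$, by Lemma~\ref{lem:excess}(1). So the four integrands cancel in pairs up to $Ce^{r-s}$, where $s$ is the larger of the distances from $x$ to $B_1\setminus B_2$ and to $B_2\setminus B_1$. Now integrate over $x$ and use $e^r=m^2$.
\end{proof}

Let $B$ and $D$ be disjoint finite unions of tiles. For a cell $q\subset D$, let $T_q$ be a tile of $B$ carrying a face of the boundary of $B$ nearest to $q$. Then
\begin{equation}\label{eq:edge}
\sum_{q\subset D}e^{-\dist(q,B\setminus T_q)/4}\le\frac C\ell\,\min\{\SA(B),\SA(D)\}\,.
\end{equation}
Indeed, the cells at distance at least $\ell/3$ from $B$ contribute an exponentially small multiple of the minimum. The others lie in at most $C\ell^{1-d}\min\{\SA(B),\SA(D)\}$ tiles. A cell within distance $u<\ell/3$ of two tiles other than its own is within $u$ of two nonparallel faces of its own tile. So each of these tiles contributes at most $C\ell^{d-2}$.

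\begin{prop}\label{prop:cut}
Let $B,D$ be as above and let $Y$ be a configuration in $B$. For $X$ in $D$ put $f=f_{X\cup Y}$ and
\[
\mathrm{cost}(X)=\int_{D^\circ}\cE_f+w^d\,\mathrm{ro}(X)\,.
\]
If $N$ rough tiles of $Y$ touch $D$, then
\[
\eps\log\int e^{[\Psi_{B\cup D}(f)-\Psi_B(f)+\mathrm{cost}(X)]/\eps}\chi(X\mid Y)\,\varpi_D(dX)\le\eta|D|+C\tau\,\SA(D)+C\ell^dN\,.
\]
\end{prop}

\begin{proof}
The set $(B\cup D)^\circ$ contains the disjoint sets $B^\circ$ and $D^\circ$, and $\cE_f\ge0$. By Lemma~\ref{lem:excess}(1),
\[
\int_{B^\circ}|\cE_f-\cE_{f_Y}|\le Ce^{-r/2}\SA(D)=C\tau\,\SA(D)\,.
\]
Hence $\Psi_{B\cup D}-\Psi_B+\int_{D^\circ}\cE_f\le I(f_X\mid f_Y)+C\tau\,\SA(D)$.

Next, \eqref{eq:dlip} gives $d_q(Y^\flat)\le d_q(Y^\flat_{T_q})+Ce^{-\dist(q,B\setminus T_q)/2}$. The first term is at most $\omega$ unless $T_q$ is rough, and it is always at most $Ce^{-\dist(q,T_q)/2}$. A tile that does not touch $D$ is at distance at least $\ell$ from it. With~\eqref{eq:edge} this yields
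\[
\Delta(Y^\flat,D)\le o(1)|D|+C\,\SA(D)/\ell+C\ell^dN\,.
\]
Now apply Proposition~\ref{prop:UL}(1).
\end{proof}

\subsection{Contours}

A tile $T$ is \emph{$i$-perfect} if $\|f_X-g\|_{L^1(T)}\le\tau^2$ for some $g\in\cM_i$. A block has \emph{label $i$} if it contains no rough tile and at most a fraction $\tau$ of its tiles fail to be $i$-perfect. A block with no label is \emph{bad}. These notions depend only on the part of $X^\flat$ in the block.

\begin{lemma}\label{lem:wall}
Let $V$ be a block or the union of two blocks sharing a face. Suppose that for every $i$, more than $\tau(w/\ell)^d$ tiles of $V$ are not $i$-perfect. Then $\int_{V^\circ}\cE_{f_X}\ge c\,\tau^{1-1/d}w^{d-1}$.
\end{lemma}

\begin{proof}
Let $\gamma_0$ be a third of the least $L^1$ distance between components of $\cM$. Say that a cell $q$ has \emph{type $i$} if $\|f_X-g\|_{L^1(q)}\le\gamma_0$ for some $g\in\cM_i$. Put $E=\int_{V^\circ}\cE_{f_X}$ and suppose that $E<c_1\tau^{1-1/d}w^{d-1}$.

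By Lemma~\ref{lem:excess}(3), at most $CE$ cells of $V^\circ$ have no type or have a neighbor that is not of the same type. These cells include the boundary of every type class. By the isoperimetric inequality in a box, some type $i$ covers all but $CE^{d/(d-1)}+CE$ cells of $V^\circ$. This number is at most $\tau w^d/2$ if $c_1$ is a small constant and $w$ is large.

By Lemma~\ref{lem:excess}(3) again, all but $C_mw^{d-1}$ tiles of $V$ lie in $V^\circ$ and are $j$-perfect for some $j$. All cells of such a tile have type $j$. So for large $w$, at most $\tau(w/\ell)^d$ tiles are not $i$-perfect, a contradiction.
\end{proof}

Two blocks are \emph{adjacent} if their closures meet. A block is \emph{correct} if it and all adjacent blocks have the same label. A \emph{contour} is a connected component of the incorrect blocks. The \emph{hull} of a finite contour is its union with the bounded components of its complement. A contour is \emph{external} if it lies in the hull of no other contour.

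We use a standard fact~\cite[Section 7.2]{FV}: in each component of the complement of a finite contour, the blocks adjacent to the contour form a connected set. These blocks are correct, so they share one label.

If $D$ is a union of contours consisting of $s$ blocks, then
\begin{equation}\label{eq:peierls}
\mathrm{cost}(X_D)\ge c\,\tau^{1-1/d}w^{d-1}s\,.
\end{equation}
To see this, take an incorrect block. Among it and its neighbors there is a bad block, or a pair of blocks sharing a face and having different labels. These blocks belong to the same contour. They either contain a rough tile or satisfy the hypothesis of Lemma~\ref{lem:wall}, and each is counted at most $C$ times.

Let $A$ be a finite union of blocks. Write $\#A$ for the number of its blocks and $\partial A$ for those adjacent to the complement, and put $S(A)=w^{d-1}\#\partial A$. Given $X$ in $A$, give all blocks outside $A$ the label $i$. Let $\Omega^i(A)$ be the set of $X$ for which every contour has its hull in $A\setminus\partial A$, and define
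\[
Z^i(A)=\int_{\Omega^i(A)}e^{\Psi_A(f_X)/\eps}\chi(X)\,\varpi_A(dX)\,.
\]
A configuration in $\Omega^i(A)$ is \emph{pure} if at most $\delta\,\#A$ blocks fail to have label $i$. Let $\hat Z^i(A)$ be the contribution of pure configurations. When it is positive, let $\nu$ be the corresponding probability measure.

We record two properties of $\nu$. First, it is invariant under translations by $\ker\pr$. Second,
\begin{equation}\label{eq:over}
\E_\nu\big[\,\eps|X_q\setminus X^\flat_q|\ \big|\ X^\flat\big]\le C\,|\{f_X=0\}\cap q|\,.
\end{equation}
For this, condition on the particles outside a bin $b$ and on $b$ being overfull. Apart from $\chi$, the density of $\nu$ depends only on $X^\flat$, and $\chi$ is monotone. So the probability of $j+1$ particles in $b$ is at most $\lam|b|/(j+1)\le1/2$ times that of $j$ particles. The expected number is therefore at most $C|b|/\eps$. In particular $\E_\nu|X_q|\le C/\eps$ for every cell $q$.

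\section{Gluing}\label{sec:glue}

This section proves the key inequality.

\begin{prop}\label{prop:glue}
There is a constant $C_1\ge1$ such that, with $\kappa=C_1\tau r$, for all $A$ and $i$,
\[
\eps\log\hat Z^i(A)\le P(h)|A|+\kappa S(A)\,.
\]
\end{prop}

Fix $A$ and $i$, and write $S=S(A)$ and $\beta=S/|A|$. For a union of tiles $B\subset A$, let $\nu_B$ be the law of $X_B$ under $\nu$, and set
\[
H(B)=-\E_\nu\log\frac{d\nu_B}{d\varpi_B}\,,\qquad\cG(B)=\eps H(B)+\E_\nu\Psi_B(f_X)\,.
\]
Then $\cG(A)=\eps\log\hat Z^i(A)$. Since $\Psi_A\le I$, Proposition~\ref{prop:UL}(1) gives $\cG(A)\le\eta|A|$. If $\cG(A)-\kappa S<-\eta|A|$, then Proposition~\ref{prop:glue} follows from~\eqref{eq:apriori}. So we may assume
\begin{equation}\label{eq:nontriv}
\cG(A)\ge-\eta|A|\,,\qquad w\beta\le2w\eta/\kappa\le2\delta\,.
\end{equation}

\subsection{A random covering}

For $u\in\{1,\dots,w/(2\ell)\}$, let $A_u$ be the union of the tiles of $A$ at $\ell^\infty$-distance at least $u\ell$ from its complement. For each $y\in\ell\Z^d$, let \emph{leaves} $A+y$ arrive at the times of an independent Poisson process of rate $1$. Each leaf carries an independent uniform mark $u$. Let $\Xi_t$ be the union of the leaves that arrive before time $t$.

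The \emph{piece} of a leaf $A+y$ arriving at time $t$ is $(A_u+y)\setminus\Xi_t$. Distinct pieces are at distance at least $\ell$ from one another.

Let $n=|A|/\ell^d$. For a function $\psi$ of a union of tiles $B\subset A$ with $\psi(\emptyset)=0$, put
\[
\langle\psi\rangle=n\int_0^\infty\E\,\psi(A_u\setminus\Xi_t)\,dt\,.
\]
By Mecke's formula, the sum of $\psi$ over the pieces, each translated back into $A$, has mean $\langle\psi\rangle/|A|$ per unit volume.

A tile lies outside $\Xi_t$ with probability $e^{-tn}$, so $\langle|B|\rangle=\E|A_u|\ge|A|-wS$. Two tiles sharing a face both lie outside $\Xi_t$ with probability $e^{-t(n+n')}$, where $n'\le S/\ell^{d-1}$. They are separated by $A_u$ for at most one value of $u$. Hence for such tiles $T,T'$,
\begin{equation}\label{eq:face}
\langle\one\{T\subset B,\ T'\not\subset B\}\rangle\le\ell\beta+\frac{2\ell}{w}\one\{T\subset\partial A\}\,.
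\end{equation}

Given a sample from $\nu$ independent of the covering, call a tile \emph{nice} if it is $i$-perfect and not rough. Let $\SA^*(B)$ be the expected area of the part of the boundary of $B$ carried by tiles that are not nice. At most a fraction $\tau+\delta$ of the tiles of $A$ are not nice, and at most a fraction $\tau$ of those in $\partial A$. Summing~\eqref{eq:face} therefore gives
\begin{equation}\label{eq:area}
\langle\SA\rangle\le CS\,,\qquad\langle\SA^*\rangle\le C\tau S\,.
\end{equation}

\begin{lemma}\label{lem:shearer}
$\langle\cG\rangle\ge\cG(A)-C\tau S$.
\end{lemma}

\begin{proof}
List the blocks of $A$ as $Q_1,Q_2,\dots$. Put $R_j=Q_1\cup\dots\cup Q_j$ and $g_j=\cG(R_j)-\cG(R_{j-1})$, so that $\sum_jg_j=\cG(A)$. Fix a union of tiles $B\subset A$. Entropy is submodular, so Lemma~\ref{lem:mod} gives
\begin{equation}\label{eq:submod}
\cG(B\cap R_j)-\cG(B\cap R_{j-1})\ge\cG\big(R_{j-1}\cup(B\cap Q_j)\big)-\cG(R_{j-1})-\cD(B\cap Q_j,\,R_{j-1}\setminus B)\,.
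\end{equation}

Apply Proposition~\ref{prop:cut} with $D=Q_j\setminus B$, together with the Gibbs variational inequality. This gives
\[
\cG(R_j)\le\cG\big(R_{j-1}\cup(B\cap Q_j)\big)+e_j+C\tau\,\SA(B;Q_j)\,.
\]
Here $\SA(B;Q_j)$ is the area of the boundary of $B$ inside $Q_j$, and
\[
e_j=\eta w^d+C\tau w^{d-1}+Cw^d\,\nu(Q_j\text{ or an adjacent block of }A\text{ is bad})\,.
\]
The case $B=\emptyset$ shows that $g_j\le e_j$. Blocks of $\partial A$ are correct, so they have $e_j\le C\tau w^{d-1}$. By purity, $\sum_je_j\le C\tau|A|/w$.

Say that $Q_j$ is \emph{split} if it meets both $B$ and its complement. Summing~\eqref{eq:submod} over the blocks that meet $B$,
\begin{equation}\label{eq:chain}
\cG(B)\ge\sum_{Q_j\subset B}g_j+\sum_{Q_j\text{ split}}(g_j-e_j)-C\tau\,\SA(B)-\cD_*(B)\,.
\end{equation}
Here $\cD_*(B)$ is the part of $\cD(B,A\setminus B)$ coming from pairs of cells in different blocks.

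We now apply $\langle\cdot\rangle$. For a block $Q$ put
\[
\theta=n\int_0^\infty\Prob(Q\not\subset\Xi_t)\,dt\,,\qquad\theta'=n\int_0^\infty\Prob(Q\not\subset\Xi_t,\ Q\cap\Xi_t\ne\emptyset)\,dt\,.
\]
These do not depend on $Q$. The number of translates of $A$ by $\ell\Z^d$ that contain $Q$, and the number that meet $Q$, are both $n(1+O(w\beta))$. Hence $1\le\theta\le1+Cw\beta$ and $\theta'\le Cw\beta$.

A block outside $\partial A$ meets $B$ with weight $\theta$ and is split with weight $\theta'$. A block of $\partial A$ meets $B$ with weight at most $\theta$, is never contained in $B$, and has $g_j-e_j\le0$. So the two sums in~\eqref{eq:chain} contribute at least
\[
\theta\,\cG(A)-\theta'\sum_je_j-\theta\sum_{Q_j\subset\partial A}e_j\ge\cG(A)-C\tau S\,,
\]
where we used~\eqref{eq:nontriv}.

It remains to bound $\langle\cD_*\rangle$. Two cells at distance $u$ are joined by a path of at most $C(1+u/\ell)$ tiles. By~\eqref{eq:face}, the weight with which the first lies in $B$ and the second does not is at most $C(\ell+u)(\beta+1/w)$. The term $1/w$ is needed only within distance $C(\ell+u)$ of $\partial A$. Cells in different blocks lie within distance $u$ of a block face. Summing gives $\langle\cD_*\rangle\le Cm^2\ell S/w\le\tau S$, and~\eqref{eq:area} completes the proof.
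\end{proof}

\subsection{Joining the pieces}

\begin{proof}[Proof of Proposition~\ref{prop:glue}]
Let $\Lambda=[0,L)^d$ with $L$ a multiple of $\ell$. Terms $O(L^{d-1})$ below may depend on all the other parameters. Condition on the covering, and let $B_1,B_2,\dots$ be the nonempty pieces of the leaves contained in $\Lambda$. Put $B=\bigcup_jB_j$ and $D=\Lambda\setminus B$, and write $\SA=\sum_j\SA(B_j)$ and $\SA^*=\sum_j\SA^*(B_j)$.

For each leaf take an independent sample from $\nu$, translate it, and keep the part in the piece. Let $Y$ be the union of these parts. Given $Y$, sample $X$ in $D$ with law proportional to $\chi(X\mid Y)\,\varpi_D(dX)$, and let $Z_D(Y)$ be the normalizing constant. The entropy of $X\cup Y$ relative to $\varpi_\Lambda$ is $\sum_jH(B_j)+\E\log Z_D(Y)$.

\emph{Step 1: conflicts between pieces.} All conflicts in $X\cup Y$ are between different pieces. For a cell $q\subset B_j$ put
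\[
t_q=\min\Big\{1,\sum_{q'\subset B\setminus B_j}e^{-\dist(q,q')}\Big\}\,,
\]
and put $t_q=0$ on $D$. By (T1), the invariance of $\nu$ under $\ker\pr$, and~\eqref{eq:over}, the expected number of particles in $q$ involved in a conflict is at most $Ct_q/\eps$.

Give each configuration in $\Lambda$ a weight $t_q$ for every particle in $q$ that is involved in a conflict. Removing all such particles leaves a conflict-free configuration, so the total weighted $\varpi_\Lambda$-measure is at most $Z_\Lambda(\lam)\exp(\lam\sum_qt_q)$. The pieces are $\ell$ apart, so $\sum_q\sqrt{t_q}\le C\tau\,\SA$. The Gibbs variational inequality now gives
\begin{equation}\label{eq:trial}
\eps\log Z_\Lambda(\lam)\ge\eps\sum_jH(B_j)+\eps\,\E\log Z_D(Y)-C\tau\,\SA\,.
\end{equation}

\emph{Step 2: a profile between the pieces.} Fix $g_*\in\cM_i$. For each nice tile $T$ of $B$, choose $g_T\in\cM_i$ witnessing that it is $i$-perfect. By Lemma~\ref{lem:mf}, choose a $C$-Lipschitz path $\gamma_T:[0,1]\to\cM_i$ from $g_T$ to $g_*$. For the other tiles let $\gamma_T\equiv g_*$. On a cell $q\subset D$ put
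\[
f=\gamma_{T_q}\big(\min\{1,\dist(q,B)/m\}\big)\,,
\]
and let $\tilde f=f+f_Y$. We claim that
\begin{equation}\label{eq:corridor}
\E\int_{\Lambda\setminus\bigcup_jB_j^\circ}\cE_{\tilde f}\le C\tau\,\SA+Cr\,\SA^*+O(L^{d-1})\,.
\end{equation}
We apply Lemma~\ref{lem:excess}(2) in three cases.
\begin{itemize}
\item At distance $s>2m$ from $B$, the profile equals $g_*$ on a ball of radius $s/3$, apart from the effect of the boundary of $\Lambda$. These points contribute at most $C\tau\,\SA+O(L^{d-1})$.
\item The points within $2m$ of the boundary of $B$ and within $10m$ of a codimension-two face of the tile grid have volume at most $Cm^2\,\SA/\ell=C\tau\,\SA$.
\item Near any other point $x$, the set $B$ looks like a half-space, bounded by a face of one tile $T$, on the ball of radius $m$ about $x$. If $T$ is nice, then $\cE_{\tilde f}(x)\le C(m^{-2}+\tau^2)$, and these points contribute at most $C\tau\ell^{d-1}$ per face. If $T$ is not nice, then $f=g_*$ on the outer side of the face, and these points contribute at most $Cr\ell^{d-1}$ per face.
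\end{itemize}
This proves~\eqref{eq:corridor}.

\emph{Step 3: the discrepancy.} Use~\eqref{eq:dlip} to compare $Y$ with $Y^\flat_{T_q}$, and take the conditional expectation given the samples with their overfull bins emptied. In a nice tile the set $\{f_Y=0\}$ has measure at most $C\tau^2$. So if $T_q$ is nice, \eqref{eq:over} bounds the conditional expectation of $d_q(Y)$ by
\[
\omega+C\tau^2e^{-\dist(q,T_q)}+Ce^{-\dist(q,B\setminus T_q)/2}\,.
\]
In any case it is at most $Ce^{-\dist(q,T_q)/2}$. By Jensen's inequality and~\eqref{eq:edge},
\begin{equation}\label{eq:disc}
\E\,\Delta(Y,D)\le o(1)|D|+C\tau\,\SA+C\,\SA^*\,.
\end{equation}

\emph{Step 4: conclusion.} Since $K\ge0$, we have $I(f\mid f_Y)\le I(\tilde f)-\sum_jI(f_Y\one_{B_j})$. By the definition of $\Psi$ and Lemma~\ref{lem:excess}(1),
\[
I(f_Y\one_{B_j})\ge\Psi_{B_j}(f_Y)+\int_{B_j^\circ}\cE_{\tilde f}-C\tau\,\SA(B_j)\,.
\]
By~\eqref{eq:IE}, $I(\tilde f)=\int_\Lambda\cE_{\tilde f}-p_*L^d+O(L^{d-1})$. Insert these bounds, \eqref{eq:corridor} and~\eqref{eq:disc} into Proposition~\ref{prop:UL}(2), and then use~\eqref{eq:trial}:
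\[
\eps\log Z_\Lambda(\lam)-p_*L^d\ge\sum_j\cG(B_j)-\eta|D|-C\tau\,\SA-Cr\,\SA^*-O(L^{d-1})\,.
\]
Average over the covering, divide by $L^d$, and let $L\to\infty$. This gives
\[
P(h)|A|\ge\langle\cG\rangle-\eta wS-C\tau\langle\SA\rangle-Cr\langle\SA^*\rangle\ge\cG(A)-C\tau rS\,,
\]
by Lemma~\ref{lem:shearer} and~\eqref{eq:area}. The last constant does not depend on $C_1$, and we take $C_1$ larger than it.
\end{proof}

\section{The phase transition}\label{sec:proof}

Define the pressure of phase $i$ by
\[
P_i(h)=\sup_{A\ne\emptyset}\frac{\eps\log\hat Z^i(A)-\kappa S(A)}{|A|}\,.
\]
Proposition~\ref{prop:glue} says that $P_i\le P$. We now show that one of the phases attains the pressure exactly.

\begin{prop}\label{prop:max}
For $|h|\le h_0$ we have $P(h)=\max_iP_i(h)$.
\end{prop}

\begin{proof}
Put $P^*=\max\{-2\eta,\max_iP_i(h)\}$. Since $P\ge-\eta$, it suffices to prove $P\le P^*$. We first show by induction on $\#A$ that, for every $i$,
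\begin{equation}\label{eq:ind}
\eps\log Z^i(A)\le P^*|A|+2\kappa S(A)\,.
\end{equation}
The empty set is trivial. For nonempty $A$, the definition of $P_i$ shows that pure configurations contribute at most half of the claimed bound on $Z^i(A)$.

Let $X\in\Omega^i(A)$ not be pure. Every block without label $i$ lies in the hull of an external contour, and a contour with $s$ blocks has a hull with at most $s^d$ blocks. So for some $j\ge0$, the number $N$ of external contours with size in $[2^j,2^{j+1})$ satisfies
\[
N\ge\delta\,\#A\cdot2^{-(d+1)(j+1)}\,.
\]
Let $D$ be the union of these $N$ contours, and put $s=\#D\ge2^jN\ge(j+1)N$. Given $j$, $N$ and $s$, the number of choices for $D$ is at most
\[
\binom{\#A}{N}C^s\le\big(e\,2^{(d+1)(j+1)}/\delta\big)^NC^s\le(C/\delta)^s\,.
\]
The same form of bound holds after we include the choices of $j$, $N$, and the labels along the inner boundaries of the contours.

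Split $B=A\setminus D$ into parts $B_0,B_1,\dots$. Here $B_0$ is the part outside the hulls of the chosen contours, and the others are the bounded components of their complements. The boundary blocks of each part are correct and share one label $i_t$, with $i_0=i$. Consequently $X_{B_t}\in\Omega^{i_t}(B_t)$, and no rough tile of $X_B$ touches $D$. We also have
\[
\sum_tS(B_t)\le S(A)+Cw^{d-1}s\,.
\]
Distinct parts are at distance at least $w$, and a segment joining two of them meets $D$. So Lemma~\ref{lem:mod} gives $\Psi_B\le\sum_t\Psi_{B_t}+\tau w^{d-1}s$.

Drop the interactions between different parts. Integrate over $X_D$ using Proposition~\ref{prop:cut} and~\eqref{eq:peierls}, and apply the induction hypothesis to each part. Since $P^*\ge-2\eta$, each choice of $D$ and labels contributes at most the claimed bound on $Z^i(A)$ multiplied by
\begin{equation}\label{eq:gain}
\exp\Big(\frac{sw^{d-1}}{\eps}\big[-c\,\tau^{1-1/d}+3\eta w+C\tau+C\kappa\big]\Big)\,.
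\end{equation}
Now $\kappa=2C_1\tau\log(1/\tau)$ and $\eta w\le\tau$, so the bracket is negative when $m$ is large. For small $\eps$, the sum over $s\ge1$ of $(C/\delta)^s$ times~\eqref{eq:gain} is less than $1/2$. This proves~\eqref{eq:ind}.

Finally let $\Lambda=[0,L)^d$ be a union of blocks, and note that $\Psi_\Lambda=-p_*L^d+O(L^{d-1})$. Given any configuration in $\Lambda$, declare the blocks outside $\Lambda$ bad. Let $D$ be the component of the incorrect blocks in $\Lambda$ that contains $\partial\Lambda$. If $\#D=s$, there are at most $C^s$ choices for $D$ and the labels along it. The bound~\eqref{eq:peierls} holds with $s$ replaced by $s-O(L^{d-1})$. Cut out $D$ as above and apply~\eqref{eq:ind} to the remaining components. We obtain
\[
\eps\log Z_\Lambda(\lam)\le(p_*+P^*)L^d+O(L^{d-1})\,,
\]
and so $P\le P^*$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:crit}]
The function $\Psi_A$ and the set of pure configurations do not depend on $h$. Hence the derivative of $\eps\log\hat Z^i(A)/|A|$ in $h$ is $\eps\,\E_\nu|X|/|A|$. All but a fraction $\tau+\delta$ of the tiles are $i$-perfect. So by~\eqref{eq:over} and Lemma~\ref{lem:mf}(3), this derivative lies in $[\rho_0-C\tau,\rho_0+C\tau]$ if $i=0$, and in $[\rho_1-C\tau,C]$ if $i\ge1$.

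These bounds on slopes pass to suprema. Thus they hold for $P_0$ and for $P_+=\max_{i\ge1}P_i$, each of which is either finite throughout $[-h_0,h_0]$ or identically $-\infty$. Take $m$ so large that $C\tau<\min\{\gamma,(\rho_1-\rho_0)/3\}$ and $\zeta(e^{h_0}-1)\le\gamma$.

By Proposition~\ref{prop:max} and~\eqref{eq:apriori}, both $P_0(0)$ and $P_+(0)$ are at most $o(1)$. For small $\eps$ and $\sigma$ it follows that
\begin{align*}
P_0(h_0)&\le(\rho_0+C\tau)h_0+o(1)<\rho_1h_0-o(1)\le P(h_0)\,,\\
P_+(-h_0)&\le-(\rho_1-C\tau)h_0+o(1)<-\rho_0h_0-o(1)\le P(-h_0)\,.
\end{align*}
Since $P=\max\{P_0,P_+\}$, both functions are finite, and $P_+-P_0$ changes sign on $[-h_0,h_0]$. It is continuous and strictly increasing, so it has a unique zero $h_c\in(-h_0,h_0)$. We have $P=P_0$ to the left of $h_c$ and $P=P_+$ to the right.

Put $\lam_c=\zeta e^{h_c}/\eps$. Then $\eps\rho_\pm(\lam_c)=P'(h_c\pm)$, and the bounds on the slopes give the theorem.
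\end{proof}

\end{document}
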